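\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\diam}{{\rm diam}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\ball}{{\rm Ball}}
\newcommand{\MST}{{\rm MST}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal Euclidean Steiner Spanners from the Analyst's TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how long a network must be in order to join every two points of a finite set by a path at most $1+\eps$ times their distance, when extra vertices are allowed. For $n$ points in $\R^d$ we construct such a network with length $O(\eps^{-d/2})$ times that of the minimum spanning tree, and with $O(\eps^{-(d-1)/2}n)$ edges. Both bounds match lower bounds of Bhore and T\'oth. For $d\geq3$ the previous exponent for the length was $(d+1)/2$. We also obtain sharp bounds for sets of intrinsic dimension $\kappa\geq 3$ in Hilbert space, with constants that do not involve the ambient dimension. The edges at each location and scale are charged to the square sum of the Jones $\beta$ numbers, which the traveling salesman theorem of Jones, Okikiolu and Schul bounds by the length of the spanning tree.

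\noindent
{\bf Mathematics Subject Classification (2020):} 68U05, 28A75
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Basic Notation and Definitions}
Terminology and earlier work come first. The new theorems are in subsection \ref{new}.

\subsubsection*{Spanners. Lightness and Sparsity}
Let $P$ be a finite subset of a real Hilbert space $H$, possibly $\R^d$, with $|P|\geq2$. We consider finite graphs $G$ with vertices in $H$, in which an edge $xy$ has length $|x-y|$. Write $d_G$ for the path distance and $\|G\|$ for the total length of the edges. We call $G$ a {\it Steiner $(1+\eps)$-spanner} for $P$ if its vertex set contains $P$ and
\[
d_G(u,v)\leq(1+\eps)|u-v|\qquad\text{for all }u,v\in P .
\]
Vertices outside $P$ are {\it Steiner points}. The {\it lightness} of $G$ is $\|G\|/\MST(P)$, where $\MST(P)$ is the length of a minimum spanning tree. The {\it sparsity} of $G$ is its number of edges divided by $|P|$.

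\subsubsection*{Nets and Homogeneous Sets}
A set is {\it $r$-separated} if its distinct points are more than $r$ apart. An {\it $r$-net} of $E$ is a maximal $r$-separated subset. We say $E$ is {\it $(K,\kappa)$-homogeneous} if, for all $R\geq r>0$, a ball of radius $R$ contains at most $K(R/r)^\kappa$ points of any $r$-separated subset of $E$. Sets of doubling dimension $\kappa$ have this property with $K=K(\kappa)$.

\subsubsection*{The Jones $\beta$ Numbers}
For a closed ball set
\[
\beta_E(\ball(x,r))=\frac1r\,\inf_{L\text{ line}}\ \sup_{y\in E\cap \ball(x,r)}\dist(y,L)\in[0,1].
\]
Given $2^{-i}$-nets $Y_i\subset Y_{i+1}$ of $E$, for $i\geq i_0$, and a constant $A>1$, put
\[
\Sigma_A(E)=\sum_{i\geq i_0}\sum_{y\in Y_i}\beta_E(\ball(y,A2^{-i}))^2\,2^{-i}.
\]
One dimensional Hausdorff measure is written $\cH^1$.

\subsection{Light Spanners with Steiner Points}
\subsubsection*{Overview}
Fix $d$. Every finite subset of $\R^d$ has a $(1+\eps)$-spanner, without Steiner points, whose lightness is bounded in terms of $\eps$ \cite{DNS,RS}. Rao and Smith \cite{RS} used this to speed up approximation schemes for the Euclidean TSP, and the dependence on $\eps$ has been studied since. Le and Solomon \cite{LS19} showed that without Steiner points the worst case lightness is $\eps^{-d}$, up to a logarithm, and the worst case sparsity is of order $\eps^{-(d-1)}$. They also discovered that Steiner points lower the exponent of the sparsity to $(d-1)/2$. This raised the question of what Steiner points do for the lightness.

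Bhore and T\'oth \cite{BT} proved that some sets in $\R^d$ require
\begin{equation}\label{BT-lower}
\text{lightness }\ \Omega(\eps^{-d/2})\qquad\text{and}\qquad\text{sparsity }\ \Omega(\eps^{-(d-1)/2}).
\end{equation}
In the plane they obtained the matching lightness $O(\eps^{-1})$, removing a logarithm of the spread from a bound in \cite{LS20}. For $d\geq3$ the best upper bound known to us is that of Le and Solomon \cite{LS23}, namely $\eps^{-(d+1)/2}$ up to factors of $\log(1/\eps)$. A gap of about $\eps^{-1/2}$ was thus left open in every dimension above two. We close it.

\subsubsection*{More Details}
Our main tool comes from geometric measure theory. It is due to Jones \cite{J} in the plane and was extended to $\R^d$ by Okikiolu \cite{Ok}. We use Schul's form of it, which is phrased with nets and holds in Hilbert space. See \cite{BM1,BM2} for corrections to the original proof.

\begin{theorem}[{\cite[Theorems 1.1 and 1.5]{Sch}}]\label{TST}
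Let $E\subset H$.

(i) If $\Gamma\supset E$ is connected and $A>1$, then $\Sigma_A(E)\leq C(A)\cH^1(\Gamma)$.

(ii) There are absolute constants $A_0>1$ and $C$ such that, if $2^{-i_0}\geq\diam(E)$, then some connected $\Gamma\supset E$ has $\cH^1(\Gamma)\leq C(\diam(E)+\Sigma_{A_0}(E))$.

The constants do not depend on $H$, on the nets, or on $i_0$.
\end{theorem}

The only other result we need is the existence of a light spanner for one fixed stretch.

\begin{theorem}[\cite{Go}, see also \cite{BLW}]\label{fixed}
Every finite metric space has a $1.01$-spanner without Steiner points whose lightness is bounded in terms of the doubling constant alone.
\end{theorem}

\subsection{New Results}\label{new}
In Section \ref{upper} we prove the following two theorems.

\begin{theorem}\label{main}
Let $d\geq2$ and $0<\eps<1$. Every finite $P\subset\R^d$ has a Steiner $(1+\eps)$-spanner $G$ with
\[
\|G\|\leq C_d\,\eps^{-d/2}\,\MST(P)\qquad\text{and at most }\ C_d\,\eps^{-(d-1)/2}|P|\ \text{ edges}.
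\]
\end{theorem}

\begin{theorem}\label{hilbert}
Let $\kappa\geq3$ and $0<\eps<1$. Every finite $(K,\kappa)$-homogeneous $P\subset H$ has a Steiner $(1+\eps)$-spanner $G$ with
\[
\|G\|\leq C\eps^{-(\kappa+1)/2}\,\MST(P)\qquad\text{and at most }\ C\eps^{-\kappa/2}|P|\ \text{ edges}.
\]
Here $C$ depends on $K$ and $\kappa$, but not on the dimension of $H$.
\end{theorem}

Together with \eqref{BT-lower}, Theorem \ref{main} gives

\begin{cor}
For each $d\geq2$ the worst case lightness of Steiner $(1+\eps)$-spanners in $\R^d$ is $\Theta(\eps^{-d/2})$. One graph attains both the optimal lightness and the optimal sparsity.
\end{cor}

In Section \ref{lower} we check that the argument behind \eqref{BT-lower} also shows that Theorem \ref{hilbert} is sharp.

\begin{theorem}\label{sharp}
For every $\kappa>1$ there are $K,c>0$ with the following property. For all small $\eps$, some finite $(K,\kappa)$-homogeneous subset of $\ell_2$ forces every Steiner $(1+\eps)$-spanner to have lightness at least $c\eps^{-(\kappa+1)/2}$ and sparsity at least $c\eps^{-\kappa/2}$.
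\end{theorem}

\begin{rem}
For $d=2$ the bound on $\|G\|$ is the theorem of \cite{BT}, and our addition is the simultaneous bound on the number of edges. For $\kappa<3$ one may apply Theorem \ref{hilbert} with exponent $3$, but we do not claim that the result is then sharp.
\end{rem}

\subsubsection*{Outline}
A path may deviate from a segment by an angle $\sqrt\eps$ at a relative cost of about $\eps$. Hence all segments in a tube of eccentricity $\sqrt\eps$ can share one edge. The task is to add up these tubes over all scales without losing a logarithm.

In subsection \ref{skip} we discard most scales. Where $P$ is nearly straight, a pair can be routed through a point of $P$ near its midpoint, at a relative cost $\beta^2$. New edges are needed only when these costs have accumulated to $\eps$.

In subsection \ref{graph} we route the remaining pairs through tubes. Near the endpoints the tubes get shorter and are allowed larger angles. The route returns to $P$ as soon as $P$ itself points in the right direction.

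The number of tubes joining two pieces of $P$ is bounded by a product of two Hausdorff contents, of dimension $d-1$ or $\kappa$. In subsection \ref{thick} we prove a packing estimate for pieces whose content is much larger than that of a segment. Tubes between the other pieces are paid for by $\beta^2$ directly. The sums are carried out in subsection \ref{count}.

\subsubsection*{Constants and a computational note}
The symbols $\lesssim$, $\sim$ and $O(\cdot)$ hide constants that depend only on $d$, or only on $K$ and $\kappa$. We have not tried to optimize them, and we make no claim about running time. The contents and the spanner of Theorem \ref{fixed} enter the analysis only, not the construction.

\section{Acknowledgements}
Several ideas are borrowed. The use of nested nets, disjoint cores and $\beta^2$ sums to keep track of length is from \cite{Sch}. Stopping when the sum of $\beta^2$ over the scales reaches a threshold goes back to Bishop and Jones \cite{BJ}. Azzam and Schul \cite{AS} used such a rule to add shortcuts of bounded stretch to a curve. Grouping pairs by direction at resolution $\sqrt\eps$ appears in \cite{LS19,BT}, and letting the angles grow geometrically towards the endpoints comes from Solomon's shallow-light trees \cite{So}. Our bundles are a variant of well separated pairs \cite{CK}, and resemble the beamlets of \cite{DH}.

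\section{Proof of Theorems \ref{main} and \ref{hilbert}}\label{upper}
\subsection{Preliminaries, Notation and Definitions}\label{prelim}
We treat two cases together:
\begin{quote}
(E) $P\subset\R^d$ with $d\geq2$, and $\kappa:=d-1$;\\
(H) $P\subset H$ is $(K,\kappa)$-homogeneous with $\kappa\geq3$.
\end{quote}
In both, an $r$-separated subset of $P$ has $\lesssim(R/r)^{\kappa+1}$ points in a ball of radius $R\geq r$. We use this without comment. Put
\[
T_1=\MST(P),\qquad T_0=|P|,\qquad \phi=8^{-m},\qquad\eps=\phi^2 ,
\]
where $m$ is a large integer. It suffices to find, for every large $m$, a graph of stretch $1+O(\eps)$ with length $\lesssim\phi^{-\kappa-1}T_1$ and $\lesssim\phi^{-\kappa}T_0$ edges. The theorems then follow by taking $\eps$ to be a small constant multiple of the prescribed value.

\subsubsection*{The tree}
Choose nested nets of $P$ at all dyadic scales and keep every third one. This gives $8^j$-nets $X_j\supset X_{j+1}$, $j\in\Z$. A {\it node} of {\it level} $j$ is a couple $Q=(x,j)$ with $x\in X_j$. It has center $x(Q)=x$ and size $s(Q)=8^j$. Its {\it parent} is $(x',j+1)$, where $x'$ is a fixed nearest point of $X_{j+1}$ to $x$. Each node has at least one child and $O(1)$ children. A node counts as its own descendant, of depth $0$. An {\it antichain} is a set of nodes none of which descends from another.

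For very negative $j$ we have $X_j=P$. So each $p\in P$ has an ancestor $Q_j(p)$ at every level. For $Q$ of level $j$ let $P_Q=\{p:Q_j(p)=Q\}$. Then
\begin{equation}\label{core}
P\cap\ball(x(Q),\tfrac13s(Q))\ \subset\ P_Q\ \subset\ \ball(x(Q),\tfrac87s(Q)).
\end{equation}
The second inclusion is a geometric series. For the first, the center of $Q_{j-1}(p)$ is within $(\frac13+\frac17)8^j<\frac128^j$ of $x(Q)$, so its parent is $Q$.

Two nodes of level $j$ are {\it near} if their centers are at most $8^{j+5}$ apart. Each node is near $O(1)$ nodes. With $A=8^6A_0$, set
\[
\beta(Q)=\beta_P(\ball(x(Q),As(Q))).
\]

\subsubsection*{Pairs}
A {\it pair} is an ordered couple $(u,v)$ of distinct points of $P$. Its line is $L_{uv}$, its direction is $\omega_{uv}=(v-u)/|v-u|$, and its {\it level} is the $j$ with
\[
8^{j+3}<|u-v|\leq8^{j+4}.
\]
If $(u,v)$ has level $j$ and $Q$ is near $Q_j(u)$, then
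\begin{equation}\label{line}
\dist(p,L_{uv})\lesssim\beta(Q)8^j\qquad\text{for all }p\in P\text{ with }|p-u|\leq2|u-v| .
\end{equation}
Indeed, $u,v,p$ lie within $O(\beta(Q)8^j)$ of one line, and $|u-v|\sim8^j$.

A {\it middle point} of $(u,v)$ is a point $p\in P$ within $|u-v|/10$ of $(u+v)/2$. Its distances to $u$ and $v$ lie between $0.4|u-v|$ and $0.6|u-v|$. By \eqref{line} and Pythagoras,
\begin{equation}\label{middle}
|\omega_{up}-\omega_{uv}|\lesssim\beta(Q),\qquad |u-p|+|p-v|\leq(1+O(\beta(Q)^2))|u-v| .
\end{equation}
Suppose we repeatedly replace a pair by one of the two halves cut out by a middle point. Then the level drops by at most one at each step, and each level occurs at most five times.

Call $Q$ a {\it gap node} if some pair $(u,v)$ of the same level, with $u\in P_Q$, has no middle point. Set $b(Q)=1$ for gap nodes and $b(Q)=\beta(Q)$ otherwise. We will count length and edges with two masses,
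\[
\mu_1(Q)=b(Q)^2s(Q),\qquad\mu_0(Q)=\#\{\text{children of }Q\}-1 .
\]
From now on $\sigma\in\{0,1\}$. Let $M_\sigma(R,n)$ be the sum of $\mu_\sigma$ over the descendants of $R$ of depth at most $n$.

\begin{lemma}\label{mass}
$\sum_Q\mu_\sigma(Q)\lesssim T_\sigma$. Hence $\sum_RM_\sigma(R,n)\lesssim(n+1)T_\sigma$.
\end{lemma}
\begin{proof}
For $\sigma=0$ the sum is $|P|-1$. For $\sigma=1$, Theorem \ref{TST}(i) applied to a minimum spanning tree gives $\sum\beta(Q)^2s(Q)\lesssim T_1$. It remains to add up the sizes of the gap nodes.

Let $G_0$ be given by Theorem \ref{fixed}, and let $(u,v)$ witness that $Q$ is a gap node. A shortest path of $G_0$ from $u$ to $v$ stays within $\frac12\sqrt{1.01^2-1}\,|u-v|<0.071|u-v|$ of $L_{uv}$. One of its edges meets the bisecting hyperplane of $u$ and $v$. That edge is longer than $|u-v|/20$, since otherwise its endpoints would be middle points. So $G_0$ has an edge of length $\sim s(Q)$ at distance $\lesssim s(Q)$ from $x(Q)$. Each edge arises in this way for $O(1)$ nodes, and $\|G_0\|\lesssim T_1$.
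\end{proof}

\begin{lemma}\label{antichain}
There is a constant $C_1\geq1$ such that every antichain $\cC$ of descendants of $R$ of depth at most $n$ satisfies
\[
\sum_{Q\in\cC}s(Q)^\sigma\leq C_1\big(s(R)^\sigma+M_\sigma(R,n)\big).
\]
\end{lemma}
\begin{proof}
For $\sigma=0$, the size of $\cC$ is at most the number of descendants of depth $n$, which is at most $1+M_0(R,n)$.

Let $\sigma=1$. We may assume $|\cC|\geq2$. Let $E$ be the set of centers of $\cC$, and let $j$ be the level of $R$. The sets $P_Q$, $Q\in\cC$, are disjoint, so by \eqref{core} the balls $\ball(x(Q),s(Q)/6)$ are disjoint. Any connected $\Gamma\supset E$ therefore has $\cH^1(\Gamma)\geq\frac16\sum_{\cC}s(Q)$. By Theorem \ref{TST}(ii), with $2^{-i_0}=4s(R)$, it is enough to show $\Sigma_{A_0}(E)\lesssim M_1(R,n)$.

The set $E$ is $8^{j-n}$-separated. So only balls $\ball(y,A_02^{-i})$ of radius at least $8^{j-n}$ contribute. For such a ball choose $l\in[j-n,j]$ with $8^l/A_0\leq2^{-i}\leq8^{l+1}$. Then $Q=Q_l(y)$ descends from $R$. The ball defining $\beta(Q)$ contains ours and has comparable radius, so our term is $\lesssim\mu_1(Q)$. Each $Q$ is used $O(1)$ times.
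\end{proof}

\subsection{Skipping Almost Flat Scales}\label{skip}
We will designate some nodes as {\it live}. A pair $(u,v)$ of level $j$ is then called {\it live} if both $Q_j(u)$ and $Q_j(v)$ are. Only live pairs will receive edges.

\begin{lemma}\label{live}
The live nodes can be chosen so that:

(a) $\sum_{Q\ \rm live}s(Q)\lesssim\eps^{-1}T_1$.

(b) For every pair $(u,v)$ there is a sequence $u=p_0,p_1,\dots,p_r=v$ in which each $(p_i,p_{i+1})$ is live, has length at most $|u-v|$, and
\[
\sum_i|p_i-p_{i+1}|\leq(1+C_2\eps)|u-v| .
\]
\end{lemma}
\begin{proof}
Let $J(Q)$ be the sum of $b^2$ over the strict ancestors of $Q$. It is finite, since $b$ decays geometrically above the scale of $\diam(P)$. Given $\xi\in[0,\eps)$, call $Q$ {\it active} if the interval $[J(Q),J(Q)+b(Q)^2)$ meets $\xi+\eps\Z$. For uniformly random $\xi$ this has probability at most $b(Q)^2/\eps$. By Lemma \ref{mass} we can fix $\xi$ so that the sizes of the active nodes add up to $\lesssim\eps^{-1}T_1$. Declare a node live if it is near an active node. This gives (a).

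Gap nodes are active. Moreover, over consecutive ancestors of one point, none of which is active, the sum of $b^2$ is less than $\eps$.

If a pair $(p,q)$ of level $j$ is not live, then $Q_j(p)$ is not active, so the pair has a middle point. Starting from $(u,v)$, split every pair that is not live at a middle point, and repeat. As $P$ is finite, we get a finite binary tree of pairs whose leaves are live and form a chain from $u$ to $v$.

For a split pair let $\rho$ be the total length of its two halves divided by its own length. By induction on the tree, the length of the chain is at most $|u-v|$ times the largest product of the factors $\rho$ along a branch.

Fix a branch, and let $y$ be the first point of its leaf. For each split pair $(p,q)$ on the branch, $|y-p|\leq(0.6+0.6^2+\cdots)|p-q|=1.5|p-q|$. Hence, if $j$ is the level of $(p,q)$, the node $Q_j(y)$ is near both $Q_j(p)$ and $Q_j(q)$. It is therefore not active, and $\rho\leq1+O(b(Q_j(y))^2)$ by \eqref{middle}. The levels that occur are consecutive, and each occurs at most five times. So the product is at most $e^{O(\eps)}$.
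\end{proof}

\subsection{Bundles and the Construction of the Graph}\label{graph}
The route of a live pair $(u,v)$ approaches $u$ in {\it stages} $k=2,3,\dots,2m$. The angle allowed at stage $k$ is
\[
\psi_k=8^{-n_k},\qquad n_k=m-\lfloor k/4\rfloor .
\]
Thus
\begin{equation}\label{psi}
\psi_2=\phi,\qquad\psi_k\sim8^{k/4}\phi,\qquad\psi_k\leq\psi_{k+1}\leq8\psi_k,\qquad\psi_k\leq\phi^{1/2}.
\end{equation}
If $(u,v)$ has level $j$, write
\[
s_k=8^{j-k},\qquad\ell_k=8^4s_k,\qquad\alpha_k=\sum_{i=0}^kb(Q_{j-i}(u)).
\]
Note that $\ell_2<|u-v|/8$, and that $\alpha_k$ depends only on $k$ and the node $Q_{j-k}(u)$.

\begin{lemma}\label{exit}
Let $(u,v)$ have level $j$, let $k\geq2$, and put $B=Q_{j-k}(u)$.

(a) If $\alpha_k<1$, there is $p\in X_{j-k}$ with $\ell_k/6\leq|p-u|\leq\ell_k/2$ and $|\omega_{up}-\omega_{uv}|\lesssim\alpha_k$.

(b) Every point of $P_B$ is within $O(\alpha_ks_k)$ of $L_{uv}$.
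\end{lemma}
\begin{proof}
If $\alpha_k\geq1$ then (b) is trivial. So assume that $\alpha_k<1$. Then none of $Q_j(u),\dots,Q_{j-k}(u)$ is a gap node. Start with $q=v$. As long as $|q-u|>0.45\ell_k$, the pair $(u,q)$ has level in $[j-k,j]$, and we replace $q$ by a middle point of it. We end with $0.18\ell_k\leq|q-u|\leq0.45\ell_k$, and \eqref{middle} gives $|\omega_{uq}-\omega_{uv}|\lesssim\alpha_k$.

The pair $(u,q)$ now has level $j-k$. Apply \eqref{line} to it and to the center $p$ of $Q_{j-k}(q)$, which is within $2s_k$ of $q$. This gives (a). Applying \eqref{line} to the points of $P_B$ gives (b).
\end{proof}

The {\it last stage} $k^*$ of a live pair is the least $k\in[2,2m]$ with $\alpha_k\leq\psi_k$. Its {\it exit point} is the point $p$ from Lemma \ref{exit}(a) for this $k$. If there is no such $k$, we put $k^*=2m$ and take the center of $Q_{j-2m}(u)$ as exit point. The pair {\it reaches} the stages $2,\dots,k^*$. By \eqref{psi},
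\begin{equation}\label{reach}
\psi_k\leq8\psi_{k-1}<8\alpha_{k-1}\leq8\alpha_k\qquad\text{if the pair reaches a stage }k>2 .
\end{equation}

\subsubsection*{Bundles}
Fix $k$. A live pair $(u,v)$ of level $j$ that reaches stage $k$ has {\it type}
\[
(B,Q)=(Q_{j-k}(u),Q_j(v)).
\]
Let $\G_k$ be the set of types that occur, over all levels. We divide the pairs of each type into {\it bundles} of stage $k$, as follows.

In case (H), two pairs are in the same bundle if they have the same nodes $Q_{j-k-n_k}(u)$ and $Q_{j-n_k}(v)$.

In case (E), let $\Pi$ and $\Pi'$ be the hyperplanes through $x(B)$ and $x(Q)$ perpendicular to $x(Q)-x(B)$. Their unit normal is within $1/100$ of $\omega_{uv}$ for each pair of this type. Tile $\Pi$ by cubes of side $\psi_ks_k$, and $\Pi'$ by cubes of side $\psi_ks_0$. Two pairs are in the same bundle if their lines meet the same cube of $\Pi$ and the same cube of $\Pi'$.

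Let $N(B,Q)$ be the number of nonempty bundles of type $(B,Q)$. To estimate it, define the {\it content} of a node $R$ by
\[
c_n(R)=\min_{\cC}\sum_{S\in\cC}\Big(\frac{s(S)}{s(R)}\Big)^{\kappa}\ \in(0,1].
\]
The minimum is over antichains $\cC$ of descendants of $R$, of depth at most $n$, for which the sets $P_S$ cover $P_R$.

\begin{lemma}\label{bundles}
Let $(B,Q)\in\G_k$, $\psi=\psi_k$ and $n=n_k$.

(a) If $(u,v)$ and $(u',v')$ are in one bundle of this type, then
\begin{equation}\label{close}
|\omega_{u'v'}-\omega_{uv}|\lesssim\psi,\qquad\dist(u',L_{uv})\lesssim\psi s_k .
\end{equation}

(b) The pairs of one bundle that reach stage $k+1$ lie in $O(1)$ bundles of that stage. If $k=2$, the reverses $(v,u)$ of the pairs of one bundle lie in $O(1)$ bundles of stage $2$.

(c) $N(B,Q)\lesssim\psi^{-2\kappa}c_n(B)c_n(Q)$.

(d) In case (E), $N(B,Q)\lesssim(1+\alpha_k/\psi)^{2\kappa}$.
\end{lemma}
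\begin{proof}
{\it Case} (H). Here $|u-u'|\lesssim\psi s_k$ and $|v-v'|\lesssim\psi s_0$, which gives (a). In (b), the levels of the defining nodes above $u$ and above $v$ change by $O(1)$, and nodes have $O(1)$ children. For (c), a descendant of $B$ of depth $i\leq n$ lies above $\lesssim8^{(n-i)\kappa}$ descendants of $B$ of depth $n$, by homogeneity. So $B$ has $\lesssim\psi^{-\kappa}c_n(B)$ descendants of depth $n$. The same holds for $Q$.

{\it Case} (E). The two lines in (a) cross $\Pi$ at points $O(\psi s_k)$ apart, and these points are within $O(s_k)$ of $u$ and $u'$. They cross $\Pi'$ at points $O(\psi s_0)$ apart. Since $\dist(\Pi,\Pi')\sim s_0$, we get \eqref{close}.

Conversely, suppose two pairs of type $(B,Q)$ satisfy \eqref{close}, and consider a hyperplane whose unit normal is within $1/10$ of $\pm\omega_{uv}$. Then:
\begin{quote}
$(*)$ If the hyperplane passes within $O(s_k)$ of $x(B)$, the two lines cross it at points $O(\psi s_k)$ apart. If it passes within $O(s_0)$ of $x(B)$, they cross it at points $O(\psi s_0)$ apart.
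\end{quote}
In (b) there are $O(1)$ possibilities for the new type. For each of them, $(*)$ and \eqref{psi} leave $O(1)$ possibilities for the two cubes.

For (c), take $S$ and $S'$ from antichains realizing $c_n(B)$ and $c_n(Q)$. Consider the pairs with $u\in P_S$ and $v\in P_{S'}$. Translate $\Pi$ and $\Pi'$, with their tilings, so that they pass through $x(S)$ and $x(S')$. Our lines cross the translates within $O(s(S))$ of $x(S)$ and within $O(s(S'))$ of $x(S')$. As $s(S)\geq\psi s_k$ and $s(S')\geq\psi s_0$, the number of couples of cubes they meet is
\[
\lesssim\Big(\frac{s(S)}{\psi s_k}\Big)^{d-1}\Big(\frac{s(S')}{\psi s_0}\Big)^{d-1}.
\]
Pairs that share both cubes satisfy \eqref{close}, by the argument for (a). By $(*)$ they lie in $O(1)$ bundles. Now sum over $S$ and $S'$.

For (d), fix one pair $(u,v)$ of type $(B,Q)$. By Lemma \ref{exit}(b), $P_B$ is within $O(\alpha_ks_k)$ of $L_{uv}$. By \eqref{line}, $P_Q$ is within $O(\alpha_ks_0)$ of $L_{uv}$. So every pair of this type satisfies \eqref{close} with $\alpha_k$ in place of $\psi$. By $(*)$, with the same replacement, their lines meet $\lesssim(1+\alpha_k/\psi)^{d-1}$ cubes in each of $\Pi$ and $\Pi'$.
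\end{proof}

\subsubsection*{The graph}
In each bundle of stage $k$ choose a pair $(u',v')$, and place a Steiner point at $u'+\ell_k\omega_{u'v'}$. Denote this point by $w_k(u,v)$ for every pair $(u,v)$ in the bundle. For each live pair $(u,v)$ put the following edges in $G$:
\begin{itemize}
\item the edge from $w_2(u,v)$ to $w_2(v,u)$;
\item the edge from $w_k(u,v)$ to $w_{k+1}(u,v)$, for $2\leq k<k^*$;
\item the edge from $w_{k^*}(u,v)$ to the exit point.
\end{itemize}
An edge that is listed several times is included once. All points of $P$ are vertices.

Charge each edge to the bundle of its first endpoint. Exit points at stage $k$ lie in $X_{j-k}$ and within $O(s_k)$ of $x(B)$, so a bundle has $O(1)$ of them. With Lemma \ref{bundles}(b), a bundle of type $(B,Q)$ is thus charged $O(1)$ edges, each of length $\lesssim s(B)$. Setting
\[
W_\sigma(k)=\sum_{(B,Q)\in\G_k}N(B,Q)\,s(B)^\sigma ,
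\]
we obtain
\begin{equation}\label{cost}
\|G\|\lesssim\sum_{k=2}^{2m}W_1(k),\qquad\#\{\text{edges of }G\}\lesssim\sum_{k=2}^{2m}W_0(k).
\end{equation}

\begin{lemma}\label{stretch}
$d_G(u,v)\leq(1+O(\eps))|u-v|$ for all $u,v\in P$.
\end{lemma}
\begin{proof}
First let $(u,v)$ be live. Write $w_k=w_k(u,v)$ and $\tilde w_k=w_k(v,u)$, and let $p$ and $\tilde p$ be the exit points of $(u,v)$ and $(v,u)$. We claim that the polygon
\begin{equation}\label{polygon}
u,\ p,\ w_{k^*},\dots,w_2,\ \tilde w_2,\ \tilde w_3,\dots,\ \tilde p,\ v
\end{equation}
has length at most $(1+C_3\eps)|u-v|$.

The {\it advance} of a side is its component along $\omega_{uv}$. The advances add up to $|u-v|$. A side with advance $a>0$ and perpendicular component $r$ has length at most $a+r^2/(2a)$.

By Lemma \ref{bundles}(a), $w_k$ is within $O(\psi_k\ell_k)$ of $L_{uv}$. For large $m$ its coordinate along $L_{uv}$, measured from $u$, lies between $0.99\ell_k$ and $1.01\ell_k$. So the side from $w_{k+1}$ to $w_k$ advances by at least $\ell_k/2$. Its length exceeds its advance by
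\[
O(\psi_k^2\ell_k)=O(8^{-k/2}\eps|u-v|).
\]
The same bound, with $k=2$, holds for the side from $w_2$ to $\tilde w_2$. If $\alpha_{k^*}\leq\psi_{k^*}$, it holds with $k=k^*$ for the two sides at $p$, by Lemma \ref{exit}(a). Otherwise these two sides have total length $O(\ell_{2m})=O(\eps|u-v|)$. The half of the polygon near $v$ is treated in the same way, and summing proves the claim.

All sides of \eqref{polygon} are edges of $G$, except for the first and the last. Those two join points of $P$ and have length at most $|u-v|/16$ each.

Put $\lambda=2C_2+4C_3$. We prove $d_G(u,v)\leq(1+\lambda\eps)|u-v|$ for all pairs, by induction over the finitely many values of $|u-v|$. Take the chain from Lemma \ref{live}(b). For each of its live pairs use \eqref{polygon}, and apply the induction hypothesis to the first and last side. This yields
\[
d_G(u,v)\leq(1+C_2\eps)(1+C_3\eps+\lambda\eps/8)|u-v|\leq(1+\lambda\eps)|u-v| ,
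\]
provided $C_2\eps\leq1$.
\end{proof}

\subsection{Thick Nodes}\label{thick}
Fix $\sigma$ and $n\geq1$, and put $\gamma=\kappa-\sigma\geq0$. Call a node $Q$ {\it thick} if
\[
c_n(Q)>2C_18^{-n\gamma},
\]
and {\it thin} otherwise. Roughly, a thin node has no more content than a segment when $\sigma=1$, and no more than a point when $\sigma=0$.

Cover $P_Q$ by the descendants of depth $n$ and apply Lemma \ref{antichain}. This gives $c_n(Q)\leq C_18^{-n\gamma}(1+M_\sigma(Q,n)/s(Q)^\sigma)$. Hence
\begin{equation}\label{rich}
s(Q)^\sigma\leq M_\sigma(Q,n)\qquad\text{for thick }Q .
\end{equation}
The point of the next estimate is that its constant does not depend on $n$.

\begin{proposition}\label{packing}
For every $p>1$,
\[
\sum_{Q\ \rm thick}c_n(Q)^p\,s(Q)^\sigma\lesssim8^{-n\gamma}\,T_\sigma ,
\]
with a constant that may also depend on $p$.
\end{proposition}
\begin{proof}
If $\gamma=0$ there are no thick nodes, so let $\gamma>0$. A thick node has at least two descendants of depth $n$, so there are only finitely many thick nodes. For $0<\eta\leq1$ let $\cS$ be the set of thick nodes with $c_n\geq\eta$, and put $U(\eta)=\sum_{Q\in\cS}s(Q)^\sigma$. We will show
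\begin{equation}\label{weak}
\eta\,U(\eta)\lesssim\log(2/\eta)\,8^{-n\gamma}\,T_\sigma .
\end{equation}
Multiplying by $\eta^{p-1}$ and summing over dyadic $\eta$ then proves the proposition.

\noindent{\bf Step 1:}
Choose an integer $1\leq h\lesssim\log(2/\eta)$ with $\sum_{i\geq h}8^{-i\gamma}\leq\eta/2$. For $Q\in\cS$, consider the descendants of $Q$ that lie in $\cS$ and have depth in $[h,n]$, and select the maximal ones. Let $\cR(Q)$ consist of the descendants of $Q$ of depth $n$ that do not descend from a selected node. The selected nodes together with $\cR(Q)$ are admissible in the definition of $c_n(Q)$. Writing $i(S)$ for the depth of $S$ below $Q$, we get
\[
\eta\,s(Q)^\sigma\leq\sum_{S\ \rm selected}8^{-i(S)\gamma}s(S)^\sigma+8^{-n\gamma}\sum_{S\in\cR(Q)}s(S)^\sigma .
\]
Sum over $Q\in\cS$. A node has one ancestor at each level, so the first terms add up to at most $\eta U(\eta)/2$. Therefore
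\begin{equation}\label{absorb}
\eta\,U(\eta)\leq2\cdot8^{-n\gamma}\sum_{Q\in\cS}\ \sum_{S\in\cR(Q)}s(S)^\sigma .
\end{equation}

\noindent{\bf Step 2:}
Cut $\Z$ into blocks of $n$ consecutive levels. Divide $\cS$ into families according to the block of the level and its residue modulo $h$. Suppose $Q'$ is a strict descendant of $Q$ in the same family. Its depth below $Q$ is in $[h,n)$, so it descends from a node selected for $Q$. It is thus incomparable with every member of $\cR(Q)$. Hence, within one family, the sets $\cR(Q)$ are disjoint and their union is an antichain.

This antichain lies at depth at most $2n$ below the maximal nodes $R$ of the family. By Lemma \ref{antichain} and \eqref{rich}, the family contributes at most $2C_1\sum_RM_\sigma(R,2n)$ to the double sum in \eqref{absorb}. Different $R$ have disjoint sets of descendants. So the contribution is at most $2C_1$ times the $\mu_\sigma$ mass of the levels in this block and the two blocks below it.

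Summing over blocks and over the $h$ residues, Lemma \ref{mass} bounds the double sum by $O(hT_\sigma)$. This is \eqref{weak}.
\end{proof}

\subsection{Counting the Bundles}\label{count}
\begin{proposition}\label{stage}
For $\sigma\in\{0,1\}$ and $2\leq k\leq2m$,
\[
W_\sigma(k)\lesssim8^{k\kappa/8}\,\psi_k^{-\kappa-\sigma}\,T_\sigma .
\]
\end{proposition}

Fix $\sigma$ and $k$. Write $\psi=\psi_k$ and $c=c_{n_k}$. The words thick and thin refer to this $\sigma$ and to $n=n_k$. If $(B,Q)\in\G_k$, then $B$ is a descendant of depth $k$ of a node near $Q$. Hence each $B$ occurs in $O(1)$ types, and each $Q$ occurs in $\lesssim8^{k(\kappa+1)}$ types. By Lemma \ref{antichain}, for each $Q$,
\begin{equation}\label{fiber}
\sum_{B:\,(B,Q)\in\G_k}s(B)^\sigma\lesssim s(Q)^\sigma+\sum_{R\text{ near }Q}M_\sigma(R,k).
\end{equation}

\subsubsection{Summing over types with a thick node}
By Lemma \ref{bundles}(c), it is enough to show that these types satisfy
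\begin{equation}\label{goal}
\sum c(B)c(Q)\,s(B)^\sigma\lesssim8^{k\kappa/8}\psi^{\gamma}T_\sigma .
\end{equation}

\noindent{\bf Case 1:} $B$ and $Q$ are thick. By H\"older's inequality and Proposition \ref{packing}, the sum is at most
\[
\Big(\sum c(B)^{16/15}s(B)^\sigma\Big)^{15/16}\Big(\sum c(Q)^{16}s(Q)^\sigma\Big)^{1/16}\lesssim8^{k(\kappa+1)/16}\psi^\gamma T_\sigma ,
\]
where both sums run over the types in this case. As $\kappa\geq1$, we have $(\kappa+1)/16\leq\kappa/8$.

\noindent{\bf Case 2:} $B$ is thick and $Q$ is thin. Then $c(B)c(Q)\leq c(B)^2$, and Proposition \ref{packing} applies directly.

\noindent{\bf Case 3:} $B$ is thin and $Q$ is thick. Then $c(B)\lesssim\psi^\gamma\leq c(Q)\leq1$. By \eqref{fiber}, Proposition \ref{packing} and Lemma \ref{mass}, the sum is
\[
\lesssim\sum_{Q\ \rm thick}c(Q)^2s(Q)^\sigma+\psi^\gamma\sum_RM_\sigma(R,k)\lesssim k\,\psi^\gamma T_\sigma .
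\]
This proves \eqref{goal}.

\subsubsection{Summing over types with two thin nodes}
For these types Lemma \ref{bundles}(c) gives
\begin{equation}\label{thin}
N(B,Q)\lesssim\psi^{-2\kappa}\psi^{2\gamma}=\psi^{-2\sigma}.
\end{equation}

Let $\sigma=0$. By \eqref{thin} we only have to count the types. Suppose $Q=Q_j(v)$ for a pair $(u,v)$ of level $j$. The centers of $Q_j(u)$ and $Q_j(v)$ are distinct and at most $8^{j+5}$ apart, so one of them lies in $X_j\setminus X_{j+5}$. A point of $P$ lies in $X_j\setminus X_{j+5}$ for at most five values of $j$. Hence only $O(T_0)$ nodes $Q$ occur. Now \eqref{fiber} and Lemma \ref{mass} give $|\G_k|\lesssim kT_0$, which is more than we need.

Let $\sigma=1$, and put $a=1+\alpha_k/\psi\geq1$. We claim that
\begin{equation}\label{flat}
N(B,Q)\lesssim a^2\psi^{1-\kappa}=(\psi+\alpha_k)^2\,\psi^{-\kappa-1}.
\end{equation}
For $\kappa\geq3$ this follows from \eqref{thin}. Otherwise we are in case (E), with $\kappa=1$ or $\kappa=2$. For $\kappa=1$ it is Lemma \ref{bundles}(d). For $\kappa=2$ it is the geometric mean of \eqref{thin} and Lemma \ref{bundles}(d).

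It remains to show
\begin{equation}\label{square}
\sum_{(B,Q)\in\G_k}(\psi^2+\alpha_k^2)\,s(B)\lesssim k^3T_1 .
\end{equation}
If $k=2$, then $\psi^2=\eps$ and each $B$ is a grandchild of a live node. So the terms $\psi^2s(B)$ add up to $O(T_1)$, by Lemma \ref{live}(a). If $k>2$, then $\psi\lesssim\alpha_k$ by \eqref{reach}. In both cases we are left with the terms $\alpha_k^2s(B)$.

By Cauchy--Schwarz, $\alpha_k^2$ is at most $k+1$ times the sum of $b^2$ over $B$ and its first $k$ ancestors. Exchange the order of summation. Using Lemma \ref{antichain}, then $b\leq1$ and Lemma \ref{mass},
\begin{align*}
\sum_{(B,Q)\in\G_k}\alpha_k^2\,s(B)
&\lesssim k\sum_{i=0}^k\sum_Sb(S)^2\sum_{B\text{ of depth }i\text{ below }S}s(B)\\
&\lesssim k^2\sum_Sb(S)^2\big(s(S)+M_1(S,k)\big)\ \lesssim\ k^3T_1 .
\end{align*}
This proves \eqref{square}. Since $k^3\lesssim8^{k\kappa/8}$, Proposition \ref{stage} follows.

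\subsubsection{Putting it all together}
By Proposition \ref{stage} and \eqref{psi},
\[
\sum_{k=2}^{2m}W_\sigma(k)\lesssim\phi^{-\kappa-\sigma}\,T_\sigma\sum_{k\geq2}8^{k\kappa/8}\,8^{-k\kappa/4}\lesssim\eps^{-(\kappa+\sigma)/2}\,T_\sigma .
\]
By \eqref{cost}, $G$ has length $\lesssim\eps^{-(\kappa+1)/2}\MST(P)$ and $\lesssim\eps^{-\kappa/2}|P|$ edges. Its stretch is $1+O(\eps)$ by Lemma \ref{stretch}. Case (H) is Theorem \ref{hilbert}. Case (E), where $\kappa=d-1$, is Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{sharp}}\label{lower}
This is the argument of \cite{BT}, with a Cantor set in place of a face of the cube.

Let $Z\subset\R^D$, $D>\kappa$, be a self-similar Cantor set of dimension $\kappa$ and diameter $1$. It is Ahlfors $\kappa$-regular. Let $F$ be a $\delta$-net of $Z$, where $\delta=C_4\sqrt\eps$ and $C_4$ is a large constant. Put $P=F\times\{0,1\}\subset\R^{D+1}\subset\ell_2$. Then $P$ is $(K,\kappa)$-homogeneous with $K$ independent of $\eps$, and $|F|\sim\delta^{-\kappa}$. Take nested dyadic nets of $F$ and join each net point to a nearest point of the next coarser net. This shows
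\[
\MST(P)\lesssim1+\sum_{\delta/2\leq2^{-i}\leq1}2^{i(\kappa-1)}\lesssim\delta^{1-\kappa}.
\]

Let $G$ be a Steiner $(1+\eps)$-spanner for $P$. For $u\in F\times\{0\}$ and $v\in F\times\{1\}$ take a shortest path from $u$ to $v$. As $1\leq|u-v|\leq\sqrt2$, it stays within $2\sqrt\eps$ of $L_{uv}$. If $\theta_e$ is the angle between an edge $e$ of the path and $\omega_{uv}$, then
\[
\sum_e|e|(1-\cos\theta_e)\leq\eps|u-v| .
\]
Call $e$ {\it good} for $(u,v)$ if $\theta_e\leq3\sqrt\eps$. For small $\eps$ the other edges have $1-\cos\theta_e\geq4\eps$. So the good edges have total length at least $3/4$.

Suppose one edge is good for both $(u,v)$ and $(u',v')$. Then the two lines pass within $2\sqrt\eps$ of a common point at distance $O(1)$ from $P$, and make an angle of at most $6\sqrt\eps$. Both cross $\R^D\times\{0\}$ and $\R^D\times\{1\}$ at an angle of at least $\pi/4$. Hence $|u-u'|$ and $|v-v'|$ are $O(\sqrt\eps)$. For large $C_4$ this forces $(u,v)=(u',v')$.

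Thus $G$ has at least $|F|^2$ edges and $\|G\|\geq\frac34|F|^2$. Its sparsity is $\gtrsim\delta^{-\kappa}$ and its lightness is $\gtrsim\delta^{-\kappa-1}$. \qed

\section{Appendix}
\subsection{Table of Notation}
\begin{tabular}{l@{\hspace{.4in}}l}
{\bf Symbol}&{\bf Meaning and location}\\[2pt]
$T_1,\ T_0,\ \phi$&$\MST(P)$, $|P|$, $\sqrt\eps=8^{-m}$; subsection \ref{prelim}\\
$Q_j(p),\ P_Q,\ x(Q),\ s(Q)$&ancestor, points, center, size; subsection \ref{prelim}\\
$b,\ \mu_\sigma,\ M_\sigma$&flatness with gaps, and masses; before Lemma \ref{mass}\\
live&Lemma \ref{live}\\
$\psi_k,\ n_k,\ s_k,\ \ell_k,\ \alpha_k$&parameters of stage $k$; around \eqref{psi}\\
$k^*$, exit point&after Lemma \ref{exit}\\
$\G_k,\ N(B,Q),\ c_n$&types, bundle count, content; before Lemma \ref{bundles}\\
$w_k,\ W_\sigma(k)$&Steiner points, cost of a stage; before \eqref{cost}\\
$\gamma$, thick, thin&subsection \ref{thick}
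\end{tabular}

\begin{thebibliography}{BLW19}

\bibitem[AS12]{AS}
Jonas Azzam and Raanan Schul.
\newblock How to take shortcuts in Euclidean space: making a set into a short quasi-convex set.
\newblock {\em Proc. London Math. Soc.}, 105:367--392, 2012.

\bibitem[BJ94]{BJ}
Christopher J. Bishop and Peter W. Jones.
\newblock Harmonic measure, $L^2$ estimates and the Schwarzian derivative.
\newblock {\em J. Anal. Math.}, 62:77--113, 1994.

\bibitem[BLW19]{BLW}
Glencora Borradaile, Hung Le, and Christian Wulff-Nilsen.
\newblock Greedy spanners are optimal in doubling metrics.
\newblock In {\em Proc. SODA}, 2019.

\bibitem[BM23a]{BM1}
Matthew Badger and Sean McCurdy.
\newblock Subsets of rectifiable curves in Banach spaces I: sharp exponents in traveling salesman theorems.
\newblock {\em Illinois J. Math.}, 67, 2023.

\bibitem[BM23b]{BM2}
Matthew Badger and Sean McCurdy.
\newblock Subsets of rectifiable curves in Banach spaces II: universal estimates for almost flat arcs.
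\newblock {\em Illinois J. Math.}, 67, 2023.

\bibitem[BT22]{BT}
Sujoy Bhore and Csaba D. T\'oth.
\newblock Euclidean Steiner spanners: light and sparse.
\newblock {\em SIAM J. Discrete Math.}, 36:2411--2444, 2022.

\bibitem[CK95]{CK}
Paul B. Callahan and S. Rao Kosaraju.
\newblock A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields.
\newblock {\em J. ACM}, 42:67--90, 1995.

\bibitem[DH02]{DH}
David L. Donoho and Xiaoming Huo.
\newblock Beamlets and multiscale image analysis.
\newblock In {\em Multiscale and Multiresolution Methods}. Springer, 2002.

\bibitem[DNS95]{DNS}
Gautam Das, Giri Narasimhan, and Jeffrey Salowe.
\newblock A new way to weigh malnourished Euclidean graphs.
\newblock In {\em Proc. SODA}, 1995.

\bibitem[Got15]{Go}
Lee-Ad Gottlieb.
\newblock A light metric spanner.
\newblock In {\em Proc. FOCS}, 2015.

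\bibitem[Jon90]{J}
Peter W. Jones.
\newblock Rectifiable sets and the traveling salesman problem.
\newblock {\em Invent. Math.}, 102:1--15, 1990.

\bibitem[LS19]{LS19}
Hung Le and Shay Solomon.
\newblock Truly optimal Euclidean spanners.
\newblock In {\em Proc. FOCS}, 2019.

\bibitem[LS20]{LS20}
Hung Le and Shay Solomon.
\newblock Light Euclidean spanners with Steiner points.
\newblock In {\em Proc. ESA}, 2020.

\bibitem[LS23]{LS23}
Hung Le and Shay Solomon.
\newblock A unified framework for light spanners.
\newblock In {\em Proc. STOC}, 2023.

\bibitem[Oki92]{Ok}
Kate Okikiolu.
\newblock Characterization of subsets of rectifiable curves in $\R^n$.
\newblock {\em J. London Math. Soc. (2)}, 46:336--348, 1992.

\bibitem[RS98]{RS}
Satish B. Rao and Warren D. Smith.
\newblock Approximating geometrical graphs via ``spanners'' and ``banyans''.
\newblock In {\em Proc. STOC}, 1998.

\bibitem[Sch07]{Sch}
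Raanan Schul.
\newblock Subsets of rectifiable curves in Hilbert space---the analyst's TSP.
\newblock {\em J. Anal. Math.}, 103:331--375, 2007. arXiv:math/0602675.

\bibitem[Sol15]{So}
Shay Solomon.
\newblock Euclidean Steiner shallow-light trees.
\newblock {\em J. Comput. Geom.}, 6, 2015.

\end{thebibliography}

\end{document}
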